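# Uniform Hölder bounds for nonlinear Schrödinger systems with simultaneous strong cooperation and strong competition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the system
$$-\Delta u_i=f_i-\beta u_i\sum_{j=1}^d a_{ij}u_j^2,\qquad i=1,\dots,d,$$
where $(a_{ij})$ is a symmetric matrix with entries of *arbitrary sign*, so that cooperation and competition diverge together as $\beta\to+\infty$. We prove that its solutions satisfy an interior Hölder estimate independent of $\beta$ if and only if $(a_{ij})$ is copositive. This holds in every dimension, and the solutions need be neither positive nor minimizing. We deduce strong convergence to a limiting profile. For nonnegative solutions whose components form competing groups, each with a positive semidefinite coupling matrix, every exponent below $1$ is admissible. In general this is false: Lipschitz bounds fail for five positive components, and with six the best exponent can be arbitrarily small.

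## 1. Introduction and main results

Standing waves for a mixture of $d$ Bose–Einstein condensates solve a system of the form
$$-\Delta u_i=f_i-\beta u_i\sum_{j=1}^d a_{ij}u_j^2\quad\text{in }\Omega\subset\mathbb R^N,\qquad i=1,\dots,d.\tag{1.1}$$
Here $\beta>0$, and $A=(a_{ij})$ is a real symmetric matrix. The components $u_i$ and $u_j$ compete if $a_{ij}>0$ and cooperate if $a_{ij}<0$. The bounded functions $f_i$ collect the potentials and all the couplings which do not grow with $\beta$.

The analysis of the limit $\beta\to+\infty$ starts from estimates which are uniform in $\beta$. This paper determines the matrices for which a uniform Hölder estimate holds. We first recall what is known.

In the purely competitive case ($a_{ii}=0$, and $a_{ij}>0$ for $i\ne j$), Wei and Weth [17] proved equicontinuity in the plane, and Caffarelli and Lin [3] obtained Hölder bounds for minimizers. Noris, Tavares, Terracini and Verzini [10] showed that, for positive solutions, $L^\infty$ bounds imply $C^{0,\alpha}$ bounds for every $\alpha<1$. Soave and Zilio [15] reached the Lipschitz norm; see [6] for variable coefficients. For competition among three or more components at a time, bounds with small exponents were proved for minimizers in [14, 7].

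Phase separation between groups of cooperating components was studied, for least energy solutions, by Soave [12]. Soave, Tavares, Terracini and Zilio [13, Section 1.2] asked what becomes of the regularity theory when some $a_{ij}$ vanish, and when cooperation and competition are mixed. They proved uniform bounds, for all $\alpha<1$ and for solutions of any sign, when the indices split into groups with $a_{ij}=0$ inside each group and $a_{ij}>0$ between different groups. In [12, 13] the cooperative couplings stay bounded, so they are part of $f_i$. Large attractive couplings appear in [2], which describes the asymptotics of least energy solutions of particular focusing systems.

As far as we know, no uniform Hölder estimate for general solutions is available when $A$ has a negative entry. The obstacle is that $|u_i|$ is then no longer subharmonic up to a bounded error. This property underlies both the exponential decay estimates and the use of the Alt–Caffarelli–Friedman formula in [10, 13, 15].

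**Notation.**

- A solution is a weak solution $u\in H^1_{\rm loc}\cap L^\infty_{\rm loc}$, with $f\in L^\infty$. It belongs to $W^{2,p}_{\rm loc}$ for all $p<\infty$, and hence is $C^1$.
- We set $\rho=(u_1^2,\dots,u_d^2)$ and $W(u)=\rho\cdot A\rho$.
- Inequalities between vectors are componentwise. The support of a vector is the set of indices of its nonzero entries.
- $A$ is *copositive* if $\xi\cdot A\xi\ge0$ for every $\xi\ge0$. A *zero* of $A$ is a vector $\zeta\ge0$, $\zeta\neq0$, with $\zeta\cdot A\zeta=0$.
- Given $T\subset\{1,\dots,d\}$, we write $\xi=(\xi_T,\xi')$, and $A_T$ is the corresponding principal submatrix.
- $[u]_{\alpha,U}$ is the Hölder seminorm on $U$, and $\operatorname{osc}_Uu$ is the diameter of $u(U)$.

### 1.1 Main results

**Theorem 1.1.** *Let $N,d\ge1$ and let $A$ be symmetric. The following are equivalent.*

*(i) $A$ is copositive.*

*(ii) There exist $\alpha\in(0,1)$ and $C>0$, depending only on $A$ and $N$, such that for every $\beta>0$ every solution of (1.1) in $B_2$ satisfies*
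$$[u]_{\alpha,B_1}\le C\big(\operatorname{osc}_{B_2}u+\|f\|_{L^\infty(B_2)}\big).\tag{1.2}$$

*(iii) Every bounded solution of (1.1) in $\mathbb R^N$ with $f=0$ is constant.*

Strict copositivity is known to be relevant to Liouville theorems for the focusing system, in which the cubic term has the opposite sign [16]. In our problem the interesting matrices are those which have zeros, since the zeros are the states that survive in the limit.

**Theorem 1.2.** *Let $A$ be copositive and $\beta_n\to+\infty$. Let $u^n$ solve (1.1) in $\Omega$ with data $\beta_n,f^n$, where $(u^n)$ and $(f^n)$ are bounded in $L^\infty(\Omega)$. Up to a subsequence, $f^n\to f$ weakly-$*$, $u^n\to u$ locally uniformly and in $H^1_{\rm loc}$, and $\beta_nW(u^n)\to0$ in $L^1_{\rm loc}$. The limit is locally Hölder continuous and satisfies*
$$W(u)\equiv0,\qquad \operatorname{div}\Big(2\sum_i\nabla u_i\otimes\nabla u_i-|\nabla u|^2I\Big)=-2\sum_if_i\nabla u_i.$$
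*Moreover, if $\zeta$ is a zero of $A$ with support $T$, then*
$$\sum_{i\in T}\zeta_i\,\frac{\Delta u_i+f_i}{u_i}=0\quad\text{weakly in }\bigcap_{i\in T}\{u_i\ne0\}.\tag{1.3}$$

Thus no division into groups has to be prescribed. The components which coexist at a point form the support of a zero of $A$. If groups are prescribed as in [12, 13], we can let the cooperation inside them diverge and still obtain all exponents below $1$.

**Theorem 1.3.** *Let $I_1,\dots,I_p$ be a partition of $\{1,\dots,d\}$. Assume that each $A_{I_h}$ is positive semidefinite, and that $a_{ij}>0$ whenever $i$ and $j$ lie in different groups. Then, for every $\alpha\in(0,1)$ and $M\geq 0$, estimate (1.2) holds with $C=C(A,N,\alpha,M)$ for all solutions such that $u_i\ge0$ and $f_i\ge-Mu_i$ for every $i$.*

Neither the sign condition on $u$ nor the group structure can be removed. To see this we use Horn's copositive form [8],
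$$h(\rho)=\Big(\sum_{i=1}^5\rho_i\Big)^2-4\sum_{i\in\mathbb Z/5\mathbb Z}\rho_i\rho_{i+1}.$$

**Theorem 1.4.** *Let $N\ge2$ and $\kappa>0$. In each of the following cases $A$ is copositive, and there is a uniformly bounded family of solutions of (1.1) in $B_1$, with $f=0$, which is unbounded in $C^{0,\alpha}(B_{1/2})$ for every $\alpha>\gamma$.*

*(i) $d=3$, $W=(\rho_3-\kappa\rho_1-\kappa\rho_2)^2$, and $\gamma=(1+\kappa)^{-1/2}$.*

*(ii) $d=5$, $W=h(\rho)$, and $\gamma=5\sqrt2/8<1$.*

*(iii) $d=6$, $W=h(\rho_1,\dots,\rho_5)+\big(\rho_6-\kappa\sum_{i\le5}\rho_i\big)^2$, and $\gamma=\frac{5\sqrt2}{8}(1+\kappa)^{-1/2}$.*

*In cases (ii) and (iii) all the components are positive.*

We use the blow-up scheme of [4, 10]. The main difficulty is that some components of a blow-up sequence may tend to infinity, at different rates, without forcing the others to vanish. We show that the relevant ones form the support of a zero of $A$, and that they can be eliminated, leaving only a competitive remainder. The other components then obey an Almgren formula. An induction on the number of diverging components takes the place of the Alt–Caffarelli–Friedman formula.

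**Structure of the paper.** Section 2 contains algebraic preliminaries and the monotonicity formula. Blow-up limits are analysed in Section 3. Theorems 1.1 and 1.3 are proved in Section 4, and Theorems 1.2 and 1.4 in Section 5. Section 6 collects consequences and open questions.

## 2. Copositive matrices and a monotonicity formula

Unless otherwise stated, $A$ is copositive. Point (a) below is classical [5].

**Lemma 2.1.** *Let $\zeta$ be a zero with support $T$, and let $\rho\ge0$.*

*(a) $A\zeta\ge0$, $A_T\zeta_T=0$, and $A_T$ is positive semidefinite.*

*(b) If $\rho\ge t\zeta$ with $t>0$, then $2t\,\zeta\cdot A\rho\le\rho\cdot A\rho$. If $0<t\le\rho_i$, then $2t|(A\rho)_i|\le\rho\cdot A\rho+a_{ii}t^2$.*

*(c) There is $c_0=c_0(A)>0$ such that, for every $j\in T$, some zero $\tilde\zeta$ satisfies $j\in\operatorname{supp}\tilde\zeta\subset\{i:\zeta_i\ge c_0\zeta_j\}$.*

*Proof.* If $y_i\ge0$ for $i\notin T$, then $\zeta+ty\ge0$ for small $t>0$. Hence $2y\cdot A\zeta+t\,y\cdot Ay\ge0$, which gives (a). For (b), evaluate the form at $\rho-t\zeta$ and at $\rho\pm te_i$.

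By (a), the zeros are the nonzero points of the finitely many polyhedral cones $\ker A_T\cap\mathbb R^T_+$. Let $\zeta^1,\dots,\zeta^J$ be a list of generators of these cones. Write $\zeta=\sum t_k\zeta^k$ with $t_k\ge0$, and choose $k$ with $t_k\zeta^k_j\ge\zeta_j/J$. Then $\zeta_i\ge t_k\zeta_i^k\ge c_0\zeta_j$ on the support of $\zeta^k$. ∎

The next lemma says that, after a linear change of the densities, the support of a zero can only compete with the other components.

**Lemma 2.2.** *Let $T$ be empty or the support of a zero. There are matrices $L,P,D$, where $P$ has nonnegative entries, such that, with $\sigma=\rho_T+L\rho'$,*
$$(A\rho)_T=A_T\sigma+P\rho',\qquad (A\rho)'=L^t(A\rho)_T+P^t\rho_T+D\rho',\tag{2.1}$$
$$\rho\cdot A\rho=\sigma\cdot A_T\sigma+\sigma\cdot P\rho'+\rho_T\cdot P\rho'+\rho'\cdot D\rho',\tag{2.2}$$
$$\rho'\cdot D\rho'\ge-C|\rho'|\,|P\rho'|\quad\text{for every }\rho'\ge0.\tag{2.3}$$

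*Proof.* If $T=\emptyset$, take $D=A$. Otherwise, let $A_*=(a_{il})_{i\in T,\,l\notin T}$. By Lemma 2.1(a), each column of $A_*$ has nonnegative scalar product with every vector of $\ker A_T\cap\mathbb R^T_+$. By Farkas' lemma it belongs to $\operatorname{ran}A_T+\mathbb R_+^T$. So $A_*=A_TL+P$, where $P$ has nonnegative entries. With $D=A_{T^c}-L^tA_*$ we get (2.1), and (2.2) follows.

Let $\zeta$ be a zero with support $T$. Given $\rho'\ge0$, the vector $\rho_T=C_1|\rho'|\zeta_T-L\rho'$ is nonnegative if the constant $C_1$ is large. For this choice $A_T\sigma=0$, and (2.3) follows from (2.2) and copositivity. ∎

For a solution of (1.1), let $e(u)=|\nabla u|^2+\frac\beta2W(u)$. Multiplying the system by $u$ and by $x\cdot\nabla u$ gives
$$\tfrac12\Delta|u|^2=|\nabla u|^2+\beta W(u)-f\cdot u,\tag{2.4}$$
$$\frac d{dr}\Big(r^{2-N}\!\int_{B_r}e(u)\Big)=2r^{2-N}\!\int_{\partial B_r}|\partial_ru|^2+r^{1-N}\!\int_{B_r}\Big(\beta W(u)+2\sum_if_i\,x\cdot\nabla u_i\Big).\tag{2.5}$$
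We need the Almgren formula and doubling estimate of [3, 1] in a form which survives weak limits.

**Lemma 2.3.** *Let $0<r_0\le\infty$, let $v\not\equiv0$ be continuous and in $H^1_{\rm loc}(B_{r_0})$, and let $\mu,\nu$ be nonnegative Radon measures. Set*
$$E(r)=r^{2-N}\mu(B_r),\qquad H(r)=r^{1-N}\int_{\partial B_r}|v|^2 .$$
*Assume that $|\nabla v|^2\le\mu\le\frac12\Delta|v|^2$ and that, for $0<r<s<r_0$,*
$$E(s)-E(r)\ge2\int_{B_s\setminus B_r}|x|^{2-N}|\partial_rv|^2+\int_r^st^{1-N}\nu(B_t)\,dt.\tag{2.6}$$
*Then $H>0$, the frequency $\mathcal N=E/H$ is nondecreasing, and*
$$(s/r)^{2\mathcal N(r)}\le H(s)/H(r)\le \mathrm e\,(s/r)^{2\mathcal N(s)}.\tag{2.7}$$
*If $\mathcal N\equiv\gamma>0$, then $v$ is homogeneous of degree $\gamma$ and $\nu=0$.*

*Proof.* The function $H$ is locally absolutely continuous and $rH'\ge2E$. So $\{H>0\}$ is an interval $(r_1,r_0)$, on which $\mathcal D:=rH'/(2H)\ge\mathcal N$. There $\mathcal N$ has locally bounded variation, and the singular part of its derivative is nonnegative. By (2.6) and the Cauchy–Schwarz inequality,
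$$r\mathcal N'\ge2\mathcal D(\mathcal D-\mathcal N)+r^{2-N}\nu(B_r)/H\ge0\quad\text{a.e.}\tag{2.8}$$
This proves the monotonicity and the first inequality in (2.7).

If $\gamma>\mathcal N(s)$, then $2\gamma(\mathcal D-\gamma)^+\le t\mathcal N'$ on $(r_1,s)$. Hence $\int_{r_1}^s(\mathcal D-\gamma)^+dt/t\le\frac12$. This gives the second inequality in (2.7), and therefore $r_1=0$.

If $\mathcal N\equiv\gamma>0$, then (2.8) forces $\mathcal D=\gamma$, $\nu=0$, and equality in the Cauchy–Schwarz inequality. So $r\partial_rv=\gamma v$. ∎

## 3. Blow-up limits with diverging components

**Definition 3.1.** A map $v:\mathbb R^N\to\mathbb R^d$ is a *profile of rank $k$* if there are a set $S$ of $k$ indices and solutions $u^n$ of (1.1) in $B_{R_n}$, with $R_n\to\infty$, $\beta_n>0$ and $\|f^n\|_\infty\to0$, such that:

- for $i\in S$, $|u_i^n(0)|\to\infty$ and $u_i^n-u_i^n(0)\to v_i$ locally uniformly;
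- for $i\notin S$, $u^n_i\to v_i$ locally uniformly.

No assumption is made on the behaviour of $\beta_n$.

**Proposition 3.2.** *Let $v$ be a nonconstant profile with $|v(x)|\le C(1+|x|)^\alpha$ for some $\alpha\in[0,1)$. Then $v_S\equiv0$. Along a subsequence, $\inf\beta_n>0$, and $e(u^n)\rightharpoonup\mu$, $\beta_nW(u^n)\rightharpoonup\nu$ as Radon measures. The triple $(v,\mu,\nu)$ satisfies the assumptions of Lemma 2.3 about every point, with $r_0=\infty$.*

*Proof.* We omit the index $n$ and set $\Lambda=\beta A\rho$, so that $\Delta u_i+f_i=u_i\Lambda_i$. Changing signs, we may assume $K_i:=u_i(0)\to+\infty$ for $i\in S$. We shall use the following fact:

(L) a continuous function of sublinear growth which solves $\Delta w=qw+c$ in $\mathbb R^N$, with constants $q\ge0$ and $c$, is constant.

Indeed its Fourier transform is supported at the origin, so it is a polynomial.

**Step 1)** *Local energy bounds.* Fix $\varphi\in C_c^\infty$ with $\int\varphi^2=1$. Write $\langle g\rangle=\int\varphi^2g$ and $G=1+\langle|\nabla u|^2\rangle$. Pointwise estimates in this step are uniform on $\operatorname{supp}\varphi$. Testing the $i$-th equation with $\varphi^2\psi$ gives
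$$\langle\nabla u_i\cdot\nabla\psi+\psi u_i\Lambda_i\rangle=O(\|\psi\|_\infty\sqrt G).\tag{3.1}$$
With $\psi=g/u_i$ we obtain
$$\langle g\Lambda_i\rangle=o(G)\quad\text{if }i\in S,\ \ g=o(K_i),\ \ |\nabla g|\le o(K_i)|\nabla u|.\tag{3.2}$$

Pass to a subsequence along which $\beta/G$ and all the $\beta K_i^2/G$ converge in $[0,\infty]$, and let
$$T=\{i\in S:\lim\beta K_i^2/G>0\}.$$
There are two cases.

- *Case I:* $\lim\beta/G>0$. Then $T=S$ and $u'$ is bounded.
- *Case II:* $\beta/G\to0$. Then $\beta(1+|u'|^2)=o(G)$.

In both cases $1+|u'|=o(K_i)$ and $G/\beta=O(K_i^2)$ for $i\in T$. If $T\ne\emptyset$, then (3.2) with $g=1$ yields $A_T\langle\rho_T\rangle=o(\min_TK_i^2)$. So the orthogonal projection of $\langle\rho_T\rangle$ on $\ker A_T$ has positive entries, and $T$ is the support of a zero.

We can therefore apply Lemma 2.2. For $l\notin T$,
$$\Lambda_l=(L^t\Lambda_T)_l+V_l+\beta(D\rho')_l,\qquad V_l:=\beta(P^t\rho_T)_l\ge0.\tag{3.3}$$
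If $l\in S\setminus T$, we are in Case II, and (3.2), (3.3) give $\langle V_l\rangle=o(G)$. By the definition of $T$, the $l$-th column of $P$ must then vanish, so $V_l\equiv0$. Set
$$X=\beta\rho_T\cdot P\rho'=\sum_{l\notin T}V_lu_l^2,\qquad Y=\beta\rho'\cdot D\rho'.$$
We have $0\le\beta(P\rho')_i\le X/\rho_i$ for $i\in T$. In Case I, (2.3) thus gives $Y\ge-o(1)X$.

For $i\in T$, use (3.1) with $\psi_i=\tilde\sigma_i/u_i$, where $\tilde\sigma=\sigma-\langle\sigma\rangle$. The oscillation of $\rho'$ is $o(K_i)$, so
$$\psi_i\to2(v_i-\langle v_i\rangle),\qquad|\nabla\psi_i-2\nabla u_i|\le o(1)|\nabla u|.$$
Summing over $T$, and using (2.1) and $\langle\tilde\sigma\rangle=0$, we find
$$\langle2|\nabla u_T|^2+\beta\tilde\sigma\cdot A_T\tilde\sigma\rangle\le C\|\psi_T\|_\infty\sqrt G+o(G+\langle X\rangle).\tag{3.4}$$

For $l\notin T$, use (3.1) with $\psi_l=u_l$ if $l\notin S$, and with $\psi_l=u_l-\langle u_l\rangle$ if $l\in S\setminus T$. We sum over $l$ and examine the three terms of (3.3).

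- The first contributes $o(G)$, by (3.2) with $g=\psi_lu_l$.
- The second contributes $\langle X\rangle$.
- In Case I the third contributes $\langle Y\rangle\ge-o(1)\langle X\rangle$. In Case II it contributes $o(G)$. Indeed $\beta u_l(D\rho')_l=o(G)$ if $l\notin S$, while for $l\in S\setminus T$ this function has oscillation $o(G)$ and $\langle\psi_l\rangle=0$.

Adding (3.4), and recalling that $A_T$ is positive semidefinite, we obtain
$$G+\langle X\rangle\le C\sqrt G+o(G+\langle X\rangle).$$
Hence $G$ and $\langle X\rangle$ are bounded.

This argument applies to every subsequence and every $\varphi$. So $\nabla u$ is bounded in $L^2_{\rm loc}$ along the original sequence. We now fix a subsequence along which $\beta$ and the $\beta K_i^2$ converge in $[0,\infty]$. Then $T=\{i\in S:\lim\beta K_i^2>0\}$ does not depend on $\varphi$, Case II means $\beta\to0$, and $X$ is bounded in $L^1_{\rm loc}$. Writing $\Lambda_i=(\Delta u_i+f_i)/u_i$ and integrating by parts, we also get, for $i\in S$ and $g$ as in (3.2),
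$$K_i\Lambda_i\to\Delta v_i,\qquad g\Lambda_i\to0\qquad\text{in distributions}.\tag{3.5}$$

**Step 2)** *$v_T\equiv0$.* Let $K=\operatorname{diag}(K_i)_{i\in T}$ and $y=\frac12K^{-1}(\sigma-\sigma(0))$. Then $y\to v_T$ locally uniformly. By (2.1),
$$K\Lambda_T=Qy+b+\beta KP\rho',\qquad Q=2\beta KA_TK,$$
where $b$ is a constant vector. The last term is $O(X/\min_T K_i)$, so it tends to $0$ in $L^1_{\rm loc}$. Hence $Qy+b\to\Delta v_T$ in distributions.

The matrices $Q$ are positive semidefinite. We may assume that an orthonormal basis of eigenvectors converges, and that the eigenvalues converge in $[0,\infty]$. Let $z$ be a limit eigenvector, $q$ the corresponding limit eigenvalue, and $w=z\cdot v_T$. Differentiating the last relation eliminates $b$. It shows that $\nabla w=0$ if $q=\infty$, and that $\Delta w-qw$ is constant otherwise. By (L), $w$ is constant. Since $v_T(0)=0$, the claim follows.

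**Step 3)** *Case II does not occur.* Suppose that $\beta\to0$, and let $l\notin T$. By (3.3) and (3.5),
$$V_lu_l+\beta u_l(D\rho')_l\to\Delta v_l\quad\text{in distributions}.$$
The oscillation of the second term tends to $0$ on every ball. If $V_l\equiv0$, it follows that $\Delta v_l$ is constant.

Otherwise $l\notin S$ and $V_l/V_l(0)\to1$ locally uniformly. We may assume $V_l(0)\to q\in(0,\infty]$. If $q<\infty$, then $\Delta v_l-qv_l$ is constant. If $q=\infty$, then $v_l=0$, because $V_lu_l^2\le X$.

By (L) and Step 2, $v$ is constant, a contradiction. Thus $\lim\beta>0$ and $T=S$.

**Step 4)** *The limit measures.* By Step 2, $\psi_T\to0$ in (3.4). So $\langle|\nabla u_T|^2\rangle\to0$ and $\beta\langle\tilde\sigma\cdot A_T\tilde\sigma\rangle\to0$. Moreover
$$\beta A_T\langle\sigma\rangle=\langle\Lambda_T\rangle-\beta\langle P\rho'\rangle\to0.$$
Since $\xi\cdot A_T\xi\le C|A_T\xi|^2$ for all $\xi$, and $\inf\beta>0$, we infer that $\beta\langle\sigma\rangle\cdot A_T\langle\sigma\rangle\to0$. Therefore $\beta\sigma\cdot A_T\sigma\to0$ in $L^1_{\rm loc}$. By (2.2),
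$$e(u)=|\nabla u'|^2+X+\tfrac12Y+o(1)\quad\text{in }L^1_{\rm loc}.$$
On the other hand, (3.3) and (3.5) give
$$|\nabla u'|^2+X+Y\to\tfrac12\Delta|v|^2\quad\text{in distributions}.$$
The negative part of $Y$ tends to $0$ in $L^1_{\rm loc}$. So $e(u)$ is bounded in $L^1_{\rm loc}$, the measures $\mu,\nu$ exist along a subsequence, and $|\nabla v|^2\le\mu\le\frac12\Delta|v|^2$.

Finally, integrate (2.5) and use weak lower semicontinuity. This gives (2.6) for all but countably many radii, and then for all radii by left continuity. ∎

From now on the sequence $u^n$ is replaced by this subsequence. Since $v_S\equiv0$, the maps $c\,v(x_0+r\,\cdot)$, with $c,r>0$, are profiles with the same set $S$. Letting $s\to\infty$ and $r\to0$ in the two inequalities (2.7), respectively, we obtain the following.

**Corollary 3.3.** *Under the assumptions of Proposition 3.2, $\mathcal N\le\alpha$ for every centre and every radius. In particular $v$ is unbounded. If moreover $|v(x)|\le C|x-x_0|^\alpha$ for all $x$, then $v$ is homogeneous of degree $\alpha$ about $x_0$, and $\nu=0$.*

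We call a nonconstant profile *conical* if it is homogeneous of some degree $\gamma\in(0,1)$, and $\Gamma=\{v=0\}$ is a linear subspace along which $v$ is invariant.

**Lemma 3.4.** *Let $v$ be conical. Then $m:=\operatorname{codim}\Gamma\ge2$, and the following hold.*

*(a) For every $x\notin\Gamma$ there is a zero $\xi^x$ with support $S\cup\operatorname{supp}v(x)$, such that $\frac12v_i(x)^2\le\xi_i^x\le2v_i(x)^2$ for $i\notin S$.*

*(b) No zero $\zeta$ with support $T\not\subset S$ has both of the following properties:*

- *$\prod_{i\in T\setminus S}v_i\not\equiv0$;*
- *on each compact subset of $\mathbb R^N\setminus\Gamma$, for large $n$,*
$$u_i^n\ne0\ \text{ and }\ f_i^n/u_i^n\ge-o(1)\ \ (i\in T),\qquad\zeta\cdot A\rho^n\le CW(u^n).\tag{3.6}$$

*Proof.* If $m=1$, then $v=t^\gamma b$ in a half-space $\{t>0\}$, with $b\neq0$. The inequality $|\nabla v|^2\le\frac12\Delta|v|^2$ gives $\gamma^2\le\gamma(2\gamma-1)$, which is false for $0<\gamma<1$.

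(a) Since $\nu=0$ and $\inf\beta_n>0$, there are points $x_n\to x$ with $W(u^n(x_n))\to0$. Let $T=S\cup\operatorname{supp}v(x)$. Lemma 2.1(b), with $t$ arbitrarily small, gives $(A\rho^n(x_n))_T\to0$. The components outside $T$ tend to $0$, so $A_T\rho_T^n(x_n)\to0$. The projection of $\rho_T^n(x_n)$ on $\ker A_T$ thus differs from it by $o(1)$. For large $n$ it is the required zero.

(b) Suppose that $\zeta$ exists. Normalize it by $\sum\zeta_i=1$, and set
$$g_n=\prod_{i\in T}|u_i^n|^{\zeta_i}\prod_{i\in T\cap S}|u_i^n(0)|^{-\zeta_i}.$$
By the concavity of the geometric mean and by (3.6),
$$\frac{\Delta g_n}{g_n}\le\sum_{i\in T}\zeta_i\frac{\Delta u_i^n}{u_i^n}\le C\beta_nW(u^n)+o(1)$$
locally outside $\Gamma$. Since $\nu=0$, the limit $g=\prod_{i\in T\setminus S}|v_i|^{\zeta_i}$ is superharmonic there. As a function on $\mathbb R^m\setminus\{0\}$, it has spherical means $cr^\tau$ with $c,\tau>0$. These are not superharmonic, because $\tau(\tau+m-2)>0$. ∎

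## 4. Uniform Hölder bounds

We first pass from Liouville theorems to estimates, keeping track of the rank.

**Lemma 4.1.** *Let $\alpha\in(0,1)$ and $0\le k\le d$. Assume that every profile of rank at least $k$ with $[v]_{\alpha,\mathbb R^N}<\infty$ is constant. Then for every $\delta>0$ there is $C$, independent of $\beta$, with the following property. If $u$ solves (1.1) in $B_2$, if $\operatorname{osc}_{B_2}u+\|f\|_\infty\le1$, and if at each point at least $k$ components have modulus at least $\delta$, then $[u]_{\alpha,B_1}\le C$.*

*Proof.* Let $\ell(x)=\frac32-|x|$. If the statement fails, there are such solutions $u^n$ for which the finite numbers
$$\Theta_n=\sup_{x\ne y\in B_{3/2}}\min\{\ell(x),\ell(y)\}^\alpha\frac{|u^n(x)-u^n(y)|}{|x-y|^\alpha}$$
tend to infinity. Choose $x_n,y_n$ at which the expression is at least $\Theta_n/2$, with $\ell_n:=\ell(x_n)\le\ell(y_n)$. Set $r_n=|x_n-y_n|$ and $\varepsilon_n=|u^n(x_n)-u^n(y_n)|\le1$. Then $R_n:=\ell_n/(2r_n)\to\infty$.

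The maps $w^n=u^n(x_n+r_n\,\cdot)/\varepsilon_n$ satisfy $[w^n]_{\alpha,B_{R_n}}\le4$. They solve (1.1) with a new value of $\beta$, and with forcing term bounded by
$$r_n^2/\varepsilon_n\le2\ell_n^\alpha r_n^{2-\alpha}/\Theta_n\to0.$$
A subsequence defines a profile $v$ with $[v]_{\alpha,\mathbb R^N}\le4$ and $\operatorname{osc}_{\overline B_1}v\ge1$.

By Corollary 3.3, $v$ is unbounded. Since $\operatorname{osc}w^n\le1/\varepsilon_n$, this forces $\varepsilon_n\to0$. So at least $k$ components of $w^n(0)$ diverge, and $v$ has rank at least $k$. This is a contradiction. ∎

**Proposition 4.2.** *For each $k=0,\dots,d$ there is $\alpha_k=\alpha_k(A,N)\in(0,1)$ such that, for $0<\alpha\le\alpha_k$, every profile of rank at least $k$ with $[v]_{\alpha,\mathbb R^N}<\infty$ is constant.*

*Proof.* For $k=d$ this follows from Proposition 3.2. Assume it for $k+1$. Let $v$ be a nonconstant profile of rank $k$ with $[v]_{\alpha,\mathbb R^N}<\infty$, and let $\Gamma=\{v=0\}$. We shall reach a contradiction when $\alpha$ is smaller than a constant depending only on $A$ and $N$.

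**Step 1)** *For each $\eta>0$ there is $\bar\alpha=\bar\alpha(\eta,A,N)>0$ such that, if $\alpha\le\bar\alpha$,*
$$\sup_{B_{2r}(x)}|v|\le2^8\inf_{B_{2r}(x)}|v|\quad\Longrightarrow\quad\operatorname{osc}_{B_r(x)}v\le\eta|v(x)|.\tag{4.1}$$
By scaling, assume $x=0$, $r=1$ and $\sup_{B_2}|v|=\frac14$. Then $|v|\ge2^{-10}$ in $B_2$. Recall that $v_S\equiv0$. For large $n$, at each point of $B_2$, the $k$ components of $u^n$ in $S$ and at least one other have modulus at least $2^{-11}/\sqrt d$.

Lemma 4.1 therefore applies to $u^n$ with $k+1$, and gives $[v]_{\alpha_{k+1},B_1}\le C(A,N)$. By Corollary 3.3,
$$\int_{B_1}|\nabla v|^2\le\alpha H(1)\le C(N)\alpha.$$
A bounded equicontinuous sequence whose Dirichlet integrals tend to $0$ has oscillation tending to $0$, by the Arzelà–Ascoli theorem. This proves (4.1).

From now on $\alpha\le\bar\alpha$, where $\eta\le\frac1{10}$ is fixed in Step 3.

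**Step 2)** *A Harnack inequality for $|v|$.* For $x\notin\Gamma$, let $s(x)$ be the supremum of the radii $r$ such that $\sup_{B_r(x)}|v|\le2\inf_{B_r(x)}|v|$. It is finite because $v$ is unbounded, and it is locally bounded away from $0$ outside $\Gamma$. We claim that
$$\Gamma\ne\emptyset\quad\text{and}\quad\operatorname{dist}(x,\Gamma)\le4s(x).\tag{4.2}$$
We use a point selection as in [11].

Suppose that $s(y)\ge s(x)/2$ for all $y\in B_{2s(x)}(x)\setminus\Gamma$. Divide a segment from $x$ to a point of this ball into four equal parts. Along each part $|v|$ changes at most by a factor $2$. So the hypothesis of (4.1) holds with $r=s(x)$. Then $0.9|v(x)|\le|v|\le1.1|v(x)|$ on $\overline B_{s(x)}(x)$, against the maximality of $s(x)$.

Hence for every $x\notin\Gamma$ there is $y\notin\Gamma$ with $|y-x|<2s(x)$ and $s(y)<s(x)/2$. Iterating, we get a convergent sequence along which $s\to0$. Its limit lies in $\Gamma$, within distance $4s(x)$ of $x$.

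**Step 3)** *Conclusion.* Translate so that $0\in\Gamma$. By Corollary 3.3, $v$ is homogeneous of degree $\alpha$ about every point of $\Gamma$. Composing the dilations about $0$ and about $x_0\in\Gamma$ shows that $v$ is invariant along $\mathbb Rx_0$. So $v$ is conical. By Lemma 3.4, the unit sphere $\Sigma$ of $\Gamma^\perp$ is connected.

By (4.2), we can apply (4.1) with $r=\frac18$ at every point of $\Sigma$. Fix $z\in\Sigma$. Chaining along great circles, and choosing $\eta$ small in terms of $c_0$ and $d$, we obtain
$$|v(x)-v(z)|^2<\frac{c_0}{4d}|v(z)|^2\quad\text{for all }x\in\Sigma.\tag{4.3}$$
Choose $j$ with $v_j(z)^2\ge|v(z)|^2/d$. Then $j\notin S$. Lemma 2.1(c), applied to $\xi^z$ and $j$, gives a zero $\zeta$ whose support $T$ contains $j$, and such that
$$v_i(z)^2\ge\tfrac12\xi^z_i\ge\tfrac{c_0}2\xi_j^z\ge\frac{c_0}{4d}|v(z)|^2\quad\text{for }i\in T\setminus S.$$
By (4.3), these components do not vanish outside $\Gamma$. So on each compact subset of $\mathbb R^N\setminus\Gamma$ we have $\rho^n\ge t\zeta$, for some $t>0$ and all large $n$. By Lemma 2.1(b), (3.6) holds. This contradicts Lemma 3.4(b). ∎

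*Conclusion of the proof of Theorem 1.1.* Assume (i). Proposition 4.2 and Lemma 4.1, with $k=0$, give (1.2) when $\operatorname{osc}_{B_2}u+\|f\|_\infty=1$. The general case follows, because multiplying $u$ and $f$ by a positive constant only changes $\beta$.

Assume (ii). Applying (1.2) to $u(R\,\cdot)$ and letting $R\to\infty$ gives (iii).

Finally, suppose that $A$ is not copositive. Let $\xi$ minimize $\xi\cdot A\xi$ on the standard simplex, with value $-\lambda<0$. Then $(A\xi)_i=-\lambda$ on the support of $\xi$. Let $w$ be a nonconstant periodic solution of $w''=-w^3$. The functions $u_i=\sqrt{\xi_i}\,w(\sqrt{\beta\lambda}\,x_1)$ form a bounded nonconstant solution with $f=0$, so (iii) fails. ∎

*Proof of Theorem 1.3.* The matrix $A$ is copositive. Call a profile *admissible* if it is defined by a sequence with $u^n\ge0$ and $f^n\ge-\delta_nu^n$, where $\delta_n\to0$. For the solutions under consideration, the proof of Lemma 4.1 produces admissible profiles, with $\delta_n=Mr_n^2$. So it suffices to exclude a nonconstant admissible profile $v$ with $|v|\le C(1+|x|)^\alpha$, $\alpha<1$.

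**Step 1)** *Reduction to a conical profile.* We use Federer's dimension reduction. Given $x_0$, let $v_r=v(x_0+r\,\cdot)/\sqrt{H(r)}$, where $H$ and $\mathcal N$ are centred at $x_0$. By (2.7), Corollary 3.3 and the subharmonicity of $|v|^2$, we have $|v_r|\le C(1+|x|)^\alpha$ uniformly in $r$. The estimate of Theorem 1.1 passes to profiles, so the maps $v_r$ are locally uniformly Hölder continuous.

Let $w$ be a limit of $v_r$ along a sequence $r\to\infty$, or along a sequence $r\to0$ if $v(x_0)=0$. By a diagonal argument, $w$ is an admissible profile, and $\int_{\partial B_1}|w|^2=1$. Let $\gamma\le\alpha$ be the corresponding limit of $\mathcal N(r)$. It is positive: in the first case because $v$ is nonconstant, and in the second by (2.7) and the Hölder continuity of $v$ at $x_0$. By (2.7) and subharmonicity, $|w|\le C|x|^\gamma$. So $w$ is nonconstant, and it is homogeneous by Corollary 3.3.

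Among the nonconstant homogeneous admissible profiles of degree in $(0,\alpha]$, choose one, again called $v$, whose subspace $\Pi$ of invariant directions has maximal dimension. If $v(x_0)=0$ for some $x_0\notin\Pi$, a limit as $r\to0$ at $x_0$ would be invariant along $\Pi+\mathbb Rx_0$. Hence $\Gamma=\Pi$, and $v$ is conical.

**Step 2)** *Conclusion.* By the assumptions on $A$, each zero $\zeta$ is supported in a single group. The vector $A\zeta$ vanishes on that group and is positive outside it.

By Lemma 3.4(a) and the continuity of $v$, the group containing $\operatorname{supp}\xi^x$ is locally constant in $x$. It is then constant on the connected set $\mathbb R^N\setminus\Gamma$. Fix $z\notin\Gamma$ and put $\zeta=\xi^z$. For every $x\notin\Gamma$ we thus have $A\zeta\le C_xA\xi^x$. Near $x$ we also have $\rho^n\ge t_x\xi^x$, for some $t_x>0$ and large $n$. By Lemma 2.1(b),
$$\zeta\cdot A\rho^n\le C_x\,\xi^x\cdot A\rho^n\le C_x'W(u^n)\quad\text{near }x.$$
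For $i\in\operatorname{supp}\zeta$ and large $n$, $u_i^n(z)>0$. The strong maximum principle gives $u_i^n>0$, and so $f_i^n/u_i^n\ge-\delta_n$. Thus (3.6) holds, in contradiction with Lemma 3.4(b). ∎

## 5. The limit problem and the failure of Lipschitz bounds

*Proof of Theorem 1.2.* By (2.4), $e(u^n)$ is bounded in $L^1_{\rm loc}$. By Theorem 1.1, a subsequence converges locally uniformly and weakly in $H^1_{\rm loc}$ to a locally Hölder map $u$ with $W(u)\equiv0$. Let $z^n=u^n-u$, and let $\omega$ be a limit measure of $|\nabla z^n|^2+\beta_nW(u^n)$. We show that $\omega$ vanishes on each of the finitely many sets
$$F_T=\{x:\operatorname{supp}u(x)=T\}.$$

Let $x_0\in F_T$. Then $T$ is empty or the support of a zero. Define $\sigma^n,X_n,Y_n$ as in Section 3, and let $\sigma=\lim\sigma^n$. Since $u'(x_0)=0$, (2.3) provides a ball $U\ni x_0$ in which, for large $n$,
$$|u_i^n|\ge c>0\ \text{ and }\ 0\le\sigma_i^n\le2\rho_i^n\ \ (i\in T),\qquad Y_n\ge-\tfrac12X_n.$$
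By (2.2),
$$\beta_n\sigma^n\cdot A_T\sigma^n+X_n+Y_n\le\beta_nW(u^n)\le\beta_n\sigma^n\cdot A_T\sigma^n+5(X_n+Y_n)\quad\text{in }U.\tag{5.1}$$
In particular $X_n$ is bounded in $L^1_{\rm loc}(U)$, and $A_T\sigma=0$ in $U$. Fix $0\le\phi\in C_c^\infty(U)$.

For $l\notin T$, test the $l$-th equation with $\phi\chi u_l^n$, where $\chi=\min\{1,\varepsilon/|(u^n)'|\}$, and use (3.3). We have
$$|\chi u_l^n|\le\varepsilon,\qquad \chi\rho_l^n\le C\varepsilon,\qquad|\nabla(\chi\rho_l^n)|\le3\varepsilon|\nabla u^n|.$$
So the terms containing $\Lambda_i=(\Delta u^n_i+f^n_i)/u^n_i$, $i\in T$, are $O(\varepsilon)$ after an integration by parts. Both $\sum_l\nabla u_l^n\cdot\nabla(\chi u_l^n)$ and $X_n+Y_n$ are nonnegative. Therefore
$$\int_{\{|(u^n)'|<\varepsilon\}}\phi\,\big(|\nabla(u^n)'|^2+X_n+Y_n\big)\le C\varepsilon.\tag{5.2}$$

For $i\in T$, test the $i$-th equation with $\phi(\sigma_i^n-\sigma_i)/u_i^n$, which tends to $0$ uniformly. Note that
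$$\nabla(\sigma_i^n-\sigma_i)=2u_i\nabla z_i^n+2\sum_{l\notin T}L_{il}u_l\nabla z_l^n+o(1)\quad\text{in }L^2_{\rm loc}.$$
Using (2.1), $A_T\sigma=0$ and $\nabla z^n\rightharpoonup0$, we get
$$\int\phi\,\big(2|\nabla z_T^n|^2+\beta_n\sigma^n\cdot A_T\sigma^n\big)\le C\int\phi\,|u'|\,|\nabla z^n|^2+o(1).\tag{5.3}$$

Let $n\to\infty$ and then $\varepsilon\to0$. Since $\nabla u'=0$ a.e. on $\{u'=0\}$, estimates (5.1)–(5.3) give $\omega(U\cap\{u'=0\})=0$. Hence $\omega(F_T)=0$, and so $\omega=0$.

The stationarity identity is now the limit of
$$\operatorname{div}\Big(2\sum_i\nabla u_i^n\otimes\nabla u_i^n-e(u^n)I\Big)=-2\sum_if_i^n\nabla u_i^n.$$
Finally, on compact subsets of the open set in (1.3), Lemma 2.1 gives
$$0\le\sum_{i\in T}\zeta_i\frac{\Delta u_i^n+f_i^n}{u_i^n}=\beta_n\zeta\cdot A\rho^n\le C\beta_nW(u^n).$$
By the strong convergence, (1.3) follows. ∎

*Proof of Theorem 1.4.* The form $h$ is copositive. Indeed, by cyclic symmetry we may assume $\rho_4\ge\rho_5$, and
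$$h(\rho)=(\rho_1-\rho_2+\rho_3-\rho_4+\rho_5)^2+4\rho_2\rho_5+4\rho_1(\rho_4-\rho_5).$$
So $A$ is copositive in all three cases. It is enough to treat $N=2$, since we can add dummy variables.

In each case we choose an orthogonal map $O$ of finite order $\ell$ which preserves $W$, and a Lipschitz loop $g$ with $g(\theta+2\pi/\ell)=Og(\theta)$.

- In (i), $\ell=2$, $O=\operatorname{diag}(-1,-1,1)$ and $g=(\cos\theta,\sin\theta,\sqrt\kappa)$.
- In (ii), $\ell=5$, $O$ is the cyclic shift $e_i\mapsto e_{i+1}$, and $g=(\cos\frac{5\theta}4,1,\sin\frac{5\theta}4,0,0)$ for $0\le\theta\le\frac{2\pi}5$.
- In (iii), we add to the data of (ii) the component $g_6=\sqrt{2\kappa}$, with $Oe_6=e_6$.

In each case $W(g)\equiv0$, $|g|$ is constant, and $|\partial_\theta g|=\gamma|g|$ a.e. Moreover $0$ is the only fixed vector of $O$ at which $W$ vanishes. In (ii) and (iii) this is because $h(1,\dots,1)=5$.

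Let $u^\beta$ minimize $\int_{B_1}e(u)$ among the $H^1$ maps with trace $g$ which satisfy $u(\mathrm e^{2\pi i/\ell}x)=Ou(x)$. By symmetric criticality, $u^\beta$ solves (1.1) with $f=0$. By (2.4) and the maximum principle, $|u^\beta|\le|g|$. In (ii) and (iii) we may replace the components by their moduli. They are then positive by the strong maximum principle.

Comparison with $r^\gamma g(\theta)$ gives $\int_{B_1}e(u^\beta)\le2\pi\gamma|g|^2$. By (2.4) and (2.5), Lemma 2.3 applies to $u^\beta$, with $\mu=e(u^\beta)$ and $\nu=\beta W(u^\beta)$. So $\mathcal N\le\gamma$, and (2.7) yields
$$\frac1r\int_{\partial B_r}|u^\beta|^2\ge\frac{2\pi}{\mathrm e}|g|^2r^{2\gamma}\qquad(0<r<1).\tag{5.4}$$

By Theorem 1.2, $u^\beta\to u$ locally uniformly along a sequence $\beta\to+\infty$, and $W(u)\equiv0$. The vector $u(0)$ is fixed by $O$, so $u(0)=0$. Since (5.4) holds for $u$, this map is not $C^{0,\alpha}$ at the origin for any $\alpha>\gamma$. Hence $(u^\beta)$ is unbounded in $C^{0,\alpha}(B_{1/2})$. ∎

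## 6. Further results and comments

**Entire solutions.** Scaling (1.2) gives more than Theorem 1.1(iii). If $A$ is copositive, every solution of $\Delta u_i=u_i\sum_ja_{ij}u_j^2$ in $\mathbb R^N$ with $|u|=o(|x|^\alpha)$ is constant, where $\alpha=\alpha(A,N)$. For the matrices of Theorem 1.3 and nonnegative solutions, this holds for every $\alpha<1$.

**Complex wave functions.** Theorem 1.1 also holds for $\mathbb C^d$-valued solutions, with $|u_j|^2$ in place of $u_j^2$. Indeed, passing to real and imaginary parts duplicates the rows and columns of $A$, and this preserves copositivity.

**The best exponent.** In Theorem 1.4 the loss of regularity comes from a closed curve of length less than $2\pi$ in the intersection of $\{W=0\}$ with the unit sphere. In case (i) this is the mechanism known for harmonic maps into circular cones [9]. In cases (ii) and (iii) the curve lies in the nonnegative orthant, and is produced by the alternation of cooperation and competition.

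The exponent in Theorem 1.1 comes from a compactness argument, and we have not computed its optimal value. We do not know whether nonnegative solutions with at most four components admit every $\alpha<1$, nor whether Theorem 1.3 holds with $\alpha=1$. Our proof that copositivity is necessary uses sign-changing solutions, and makes no claim about the smaller class of nonnegative ones.
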